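\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\DEF}[1]{\textbf{\emph{#1}}}
\newcommand{\Query}{\textnormal{\textsc{Query}}}
\newcommand{\Forks}{\textnormal{\textsc{Forks}}}
\newcommand{\Build}{\textnormal{\textsc{Build}}}
\newcommand{\Tour}{\textnormal{\textsc{Tour}}}

\title{Polygon Triangulations and Medial Axes\\ with a Linear Number of I/Os}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simple polygon with $n$ vertices can be triangulated in $O(n)$ time, but in external memory the best known bound has been the cost of sorting. In the mid-1990s, Arge, Vengroff, and Vitter asked whether $O(n/B)$ I/Os suffice when the vertices are given in boundary order, where $B$ is the block size. We show that they do:
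\begin{enumerate}
\item There is a deterministic algorithm that triangulates a simple polygon in $O(n)$ time and $O(1+n/B)$ I/Os. It is cache-oblivious and needs no tall-cache assumption: a cache of ten blocks is enough.
\item Within the same bounds, we can output the triangulation as sorted adjacency lists, and compute the shortest path between two vertices.
\item With disks in place of vertical segments, the same algorithm computes the medial axis of a simple polygon in general position, again in $O(n)$ time and $O(1+n/B)$ I/Os.
\end{enumerate}
These bounds match the cost of reading the input.
\end{abstract}

\section{Introduction}

\subsection{Linear time and linear I/O}

In the \emph{external-memory model}~\cite{AV88}, data moves in blocks of $B$ words between an unbounded memory and a cache of $M$ words, and we count the block transfers, or \emph{I/Os}. Scanning $n$ words takes $\Theta(1+n/B)$ I/Os, whereas sorting them takes $\Theta(\frac nB\log_{M/B}\frac nB)$. An algorithm is \emph{cache-oblivious}~\cite{FLPR12} if it does not know $M$ or $B$. Its I/Os are counted under an optimal replacement policy. Many cache-oblivious algorithms need a \emph{tall cache}, $M\ge B^{1+\varepsilon}$, and for optimal sorting an assumption of this kind is unavoidable~\cite{BF03}.

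A linear running time does not by itself bring a problem down to the scanning bound. Permuting an array takes linear time, yet in the standard model it is as expensive as sorting for most values of the parameters~\cite{AV88}. It is therefore natural to ask which of the classical linear-time results in computational geometry survive in external memory.

\subsection{The polygon triangulation problem}

Perhaps the best known of these results concerns triangulating a simple polygon. An $O(n\log n)$-time algorithm was given by Garey et al.~\cite{GJPT78}. After several improvements (e.g.,~\cite{TV88,Seidel91}), Chazelle~\cite{Chazelle91} obtained linear time. The fast algorithms first compute the \emph{trapezoidal decomposition}, formed by extending vertical segments from every vertex until they hit the boundary. A triangulation is then extracted from it~\cite{CI84,FM84}.

Throughout the paper, the input is an array that holds the $n$ vertices in counterclockwise order. Neighbors along the boundary are thus neighbors in memory. The two ends of a diagonal, however, may be stored arbitrarily far apart, and to meet the scanning bound we must discover $\Omega(B)$ diagonals per I/O on average.

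\subsection{Two questions}

Arge, Vengroff, and Vitter~\cite{AVV07} showed how to triangulate a simple polygon within the sorting bound, and they left the following problem open:
\begin{center}
\it Question 1: can a simple polygon, given in boundary order, be triangulated with $O(n/B)$ I/Os?
\end{center}
To our knowledge, their bound has not been improved, even with randomization and with knowledge of $M$ and $B$.

A second basic structure is the \emph{medial axis}, the set of centers of maximal disks in the polygon. It is essentially the Voronoi diagram of the edges and vertices. Chin, Snoeyink, and Wang~\cite{CSW99} compute it in linear time, using Chazelle's algorithm as a first step. In external memory, the best approach we know is the general randomized construction of abstract Voronoi diagrams by Crauser et al.~\cite{CFMMR98}, which again has the cost of sorting.
\begin{center}
\it Question 2: can the medial axis of a simple polygon be computed with $O(n/B)$ I/Os?
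\end{center}

\subsection{Our contributions}

We answer both questions positively. Call an algorithm \DEF{scan-optimal} if it is deterministic and cache-oblivious, uses $O(n)$ time and space, and performs $O(1+n/B)$ I/Os whenever $M\ge 10B$. A word holds a real number or an $O(\log n)$-bit integer.

\begin{enumerate}
\item We give scan-optimal algorithms for the trapezoidal decomposition (Corollary~\ref{cor:trap}) and for triangulation (Theorem~\ref{thm:tri}). They use only coordinate comparisons and orientation tests.

\item The order of the output matters in this model, since we cannot afford to sort it afterwards. We produce the neighbors of each vertex in angular order, with the vertices in boundary order. As an application, we get a scan-optimal shortest path algorithm (Corollary~\ref{cor:path}).

\item We give a scan-optimal algorithm for the medial axis of a polygon in general position (Theorem~\ref{thm:medial}). It does not begin by triangulating the polygon. It is the algorithm of item~1 with different constant-time primitives.
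\end{enumerate}

If $B$ is known, then $M\ge 2B$ suffices. Indeed, for $B\ge10$ we can simulate ten blocks of size $\lfloor B/10\rfloor$ in one half of the cache and use the other half as a transfer buffer, and for $B<10$ the time bound is enough. Question~1 is thus settled for the whole range of parameters. We should say at the outset that the constants hidden in our bounds are enormous, so the results are of asymptotic interest only.

\subsection{Related work}

Chazelle's algorithm~\cite{Chazelle91} builds coarse decompositions of subchains bottom-up, keeps their regions of bounded degree, and then uses them to refine the decomposition of the whole polygon top-down. Amato, Goodrich, and Ramos~\cite{AGR01} gave a randomized linear-time algorithm that also relies on regions bounded by a constant number of subchains. Chan~\cite{Chan26} recently obtained the optimal running time for polygons with holes. For the medial axis, the linear bound of~\cite{CSW99} was preceded by a linear bound for convex polygons~\cite{AGSS89} and an $O(n\log^*n)$ expected bound in general~\cite{Devillers92}. The algorithm of~\cite{CSW99} cuts the polygon into histograms and merges their Voronoi diagrams.

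The work closest to ours is the recent simplification of Chazelle's algorithm by Dallant and Iacono~\cite{DI26}. They store a decomposition of \emph{constant} size for each subchain in a hierarchy, use these decompositions for sublinear ray shooting, and let the stored chords guide the search for a balanced chord of a larger polygon. Their result is a time bound. Stopping their recurrence $T(m)=2T(m/2)+O(m^{7/8})$ at $m\approx M$ suggests $O(n/B+n/M^{1/8})$ I/Os, which would be linear only for a very tall cache. A better exponent would not remove the need for a tall cache. In each round of their search the subchains get shorter, but their number may grow by a constant factor, so the search is not confined to $O(1)$ blocks once the subchains are shorter than $B$.

\subsection{Our techniques}

We follow Chazelle's two-phase plan, with constant-size decompositions as in~\cite{DI26}. Lemmas~\ref{lem:query} and~\ref{lem:refine} below are counterparts of Lemmas~8 and~14 of~\cite{DI26}; we prove them in the form that we need. The new ingredients are as follows.
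\begin{itemize}
\item We search for \emph{forks}, which are vertical segments that touch the boundary three times. A fork that touches three subchains survives the deletion of all other subchains. At every level of the search, we therefore branch over triples of subchains, delete everything else, and check the resulting candidates on the way back. A recursive call then reads only three contiguous pieces of the data structure, and these shrink together. This is why no tall cache is needed.
\item The top-down phase visits a region once for each of its sides and recomputes its subdivision at each visit. The output then appears directly in boundary order.
\item All geometry is confined to five facts (Lemma~\ref{lem:facts}), and these turn out to hold for maximal disks as well.
\end{itemize}

\subsection{Open questions}

\begin{itemize}
\item Is there a scan-optimal triangulation algorithm with reasonable constants?
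\item Can the constrained Delaunay triangulation of a simple polygon be computed with $O(n/B)$ I/Os?
\item What is the I/O complexity of triangulating a polygon with $h$ holes, as a function of $n$ and $h$?
\end{itemize}

\section{Fibers, maps, and forks}\label{sec:maps}

Let $P$ be the boundary of the polygon. Until Section~\ref{sec:medial} we assume that the vertices have distinct $x$-coordinates, which can be arranged by a symbolic shear. Let $\Phi$, the \DEF{frame}, be a large circle around $P$. We identify a set of edges with its union.

\paragraph{Chains.}
Fix $k=2^{32}$, and let $L$ be the largest integer with $k^L<n$. For $0\le\ell\le L$, cut the sequence of edges into consecutive groups of $k^\ell$ edges, the last of which may be shorter. These are the \DEF{level-$\ell$ chains}. Each is a simple path, and there are $n_\ell\le 2n/k^\ell$ of them. A chain of level $\ell\ge1$ is the union of at most $k$ chains of level $\ell-1$, its \DEF{children}. The \DEF{key vertices} of a chain are its two endpoints and its leftmost vertex.

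\paragraph{Fibers.}
Let $K$ be a nonempty set of edges. Take the disk bounded by $\Phi$ and cut it open along $K$. The boundary points of the resulting surface are the \DEF{ports} of $K$. Each port is \emph{located} at a point of $K\cup\Phi$, and the two sides of an edge carry different ports. The ports form closed \emph{boundary cycles}, which we orient with the surface on their left. The \DEF{anchors} at a vertex are the ports located there.

A \DEF{fiber} of $K$ is a maximal vertical segment in the surface, and its \DEF{contacts} are the ports on it. Every port is a contact of exactly one fiber. Most fibers have two contacts. Suppose, however, that all edges of $K$ at a vertex $v$ leave $v$ to the same side. Then one fiber grazes $v$ and has three contacts, and if there are two such edges, the port between them is a fiber by itself. A fiber with at least three contacts is a \DEF{fork}. A fiber \DEF{touches} a chain if it has a contact located on that chain.

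A \DEF{query} on a set of edges $A$ is a vertical ray leaving a port of some $K\supseteq A$. Its answer is the first point of $A\cup\Phi$ on the ray after its origin.

\paragraph{Maps.}
An \DEF{$\ell$-map} is a pair $(K,W)$, where $K$ is a nonempty union of level-$\ell$ chains and $W$ is a finite set of fibers of $K$, called \DEF{walls}. We require that $W$ contain the fibers of all anchors of $K$ at the key vertices of these chains. The contacts of the walls are \DEF{marked}. They cut the boundary cycles into open \DEF{arcs}.

The following lemma contains all the geometry used up to Theorem~\ref{thm:tour}. It is stated with some slack so that it also covers disks.

\begin{lemma}\label{lem:facts}
The following hold.
\begin{enumerate}
\item[\rm(F1)] A fiber has between one and four contacts, at most two of them on the frame. The fibers of $K$ are the points of a finite plane graph $G(K)$. A fiber with $j$ contacts is a point of degree $j$, and its contacts correspond to the $j$ angles around this point, in such a way that the boundary cycles are the facial walks of $G(K)$.

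\item[\rm(F2)] A vertex has at most four anchors, and they depend only on the edges of $K$ at that vertex. In an $\ell$-map, every boundary cycle has a marked port, and $G(K)-W$ has no cycle. Every arc is located on the frame, or on one level-$\ell$ chain minus its endpoints, or at one endpoint of such a chain. In the last two cases we call the chain the \DEF{carrier} of the arc, choosing either one if two chains of $K$ qualify.

\item[\rm(F3)] Let $(K,W)$ be an $\ell$-map, and let $K^*\subseteq K$ be a nonempty union of level-$\ell$ chains. Call an arc \DEF{retained} if it is on the frame or its carrier is in $K^*$. A retained arc is also a piece of a boundary cycle of $K^*$. Any three contacts of a fiber of $K$ that lie on retained arcs are contacts of one fiber of $K^*$. If all its contacts lie on retained arcs, then it is a fiber of $K^*$, with the same contacts in the same cyclic order.

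\item[\rm(F4)] A query on one edge takes $O(1)$ time. The answer for a union of $O(1)$ sets follows in $O(1)$ time from the answers for the sets. The fiber of $K$ at a given port can be found with $O(1)$ queries on $K$.

\item[\rm(F5)] Let $A$ be a chain with $k$ children, and let $a,b$ be two children such that no fiber of $A$ touches both. From the answers to a query on the other children, we can compute in $O(1)$ time a port $u$ of $A$ with the following property. For $c\in\{a,b\}$, if the fiber of $A$ at $u$ does not touch $c$, then leaving out $c$ does not change the answer for $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(F1) The graph $G(K)$ is the usual dual of the trapezoidal decomposition. Its nodes are the fibers through vertices, together with the leftmost and rightmost points of $\Phi$. The fibers of each open trapezoid form an edge, whose two sides correspond to the top and bottom of the trapezoid.

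(F2) A vertex has at most two ports. The anchors at the endpoints of the chains mark every boundary cycle other than the frame, and they confine the arcs as stated. (Arcs located at a single endpoint do not occur here.) Let $v$ be the leftmost vertex of a connected component of $K$. It is a key vertex, so the fork at $v$ is a wall. This fork ends on the frame or on a component that extends further to the left. By induction from left to right, the union $Z$ of $K$, $\Phi$, and the walls is connected, and the frame has a marked port. A cycle in $G(K)-W$ would give a closed curve that avoids $Z$ and crosses some two-contact fiber exactly once. This curve would separate the two ends of that fiber, although both belong to $Z$.

(F3) Near a port on a retained arc, the surfaces of $K$ and $K^*$ coincide. Hence a fiber whose contacts are all retained ends at the same ports and grazes the same vertex, if any, in $K^*$. It gains no contacts because $K^*\subseteq K$. The statement about three contacts is a special case, since a vertical fiber has at most three.

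(F4) Only the last claim needs comment. We shoot from the port in each direction in which its fiber extends, and we continue past the point hit if it is a vertex that the fiber only grazes. A vertical line contains at most one vertex.

(F5) Let $z$ be the first point of the ray on the other children or on $\Phi$. Let $u$ be the port of $A$ at which the ray arrives at $z$. All points of $A$ strictly between the origin and $z$ lie on $a\cup b$. Two consecutive ones are locations of contacts of a common fiber of $A$, so they all lie on the same child. The last of them is the location of a contact of the fiber at $u$. Thus, if this fiber does not touch $c$, the ray does not meet $c$ before $z$.
\end{proof}

\paragraph{Regions.}
A \DEF{region} of an $\ell$-map is a connected component of $G(K)-W$. We close each of its loose ends by a new point, called a \DEF{terminal}, which stands for the wall at that end. By (F2), a region is a tree with at least one terminal. Its \DEF{degree} is its number of terminals. By (F1), the terminals cut the walk around a region of degree $d$ into $d$ arcs of the map, and these contain all contacts of the fibers in the region. Each arc belongs to exactly one region, and there are at most $4|W|$ arcs in total.

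To walk around a region, we follow an arc until it ends at a contact of a wall, and we continue from the adjacent contact of that wall on the other side of the same edge of $G(K)$. The regions are therefore determined by the order of the marked ports along the boundary cycles and around each wall.

Suppose that we add walls, and that $R'$ is one of the pieces into which a region $R$ is cut. The walk around $R$ is obtained from the walk around $R'$ by inserting an \DEF{excursion} at each new terminal of $R'$. The excursion goes around everything behind the new wall, and it contains all contacts of that wall.

A fork is \DEF{essential} for a map if it has contacts on at least three different arcs. To \DEF{complete} a map is to add all its essential forks as walls.

\begin{lemma}\label{lem:tree}
Let $(K,W)$ be an $\ell$-map.
\begin{enumerate}
\item[\rm(a)] A region of degree $d$ contains at most $d$ essential forks.
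\item[\rm(b)] Let $W'\supseteq W$ be a finite set of fibers. A region of $(K,W')$ contains an essential fork of $(K,W)$ if and only if its arcs lie in at least three different arcs of $(K,W)$.
\item[\rm(c)] After the map is completed, every region has degree at most two.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Removing a fiber with $j$ contacts splits its region into $j$ branches, and the walk between consecutive contacts goes around one branch. So the fiber is essential exactly when at least three branches contain terminals, that is, when it has degree at least three in the subtree spanned by the terminals. This subtree has at most $d$ leaves, and hence at most $d$ such points.

(b) The ``only if'' part is immediate. Conversely, let $R'$ be a piece of a region $R$. Call a terminal of $R'$ \emph{active} if it is a terminal of $R$ or has a terminal of $R$ behind it. The walk around $R'$ passes from one arc of $R$ to another only at an active terminal. So if the arcs of $R'$ lie in three different arcs of $R$, then $R'$ has three active terminals. The point of $R'$ where the paths between them meet is an essential fork of $R$.

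(c) In the completed map every terminal is active, because an essential fork has terminals in at least three branches. A region of degree at least three would thus contain an essential fork of $(K,W)$, as in (b). But all such forks have become walls.
\end{proof}

\paragraph{Representation.}
The record of an edge holds its index and the coordinates of its endpoints and of their neighbors on $P$. A port is stored with a copy of the record of its edge (or a flag for the frame), its side, and its $x$-coordinate, which will always be that of a vertex. Ports can then be compared, along a boundary cycle or along a vertical line, by coordinate comparisons and orientation tests, without accessing any other data. A fiber is stored as its list of contacts. A region is stored as the cyclic list of its arcs, each with its two ends and a pointer to its carrier. Given the walls, we can find the regions of a map with $O(1)$ walls in $O(1)$ time. The same holds for the pieces into which $O(1)$ new walls cut a region of constant degree.

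\section{A sublinear algorithm for finding forks}\label{sec:forks}

Let $A$ be a chain of level $\ell\ge1$. Take the $(\ell-1)$-map on $A$ that has only the required walls, of which there are at most $12k$, and complete it. We call the result the \DEF{sketch} of $A$. By Lemma~\ref{lem:tree}, it has at most $60k$ walls and at most $240k$ regions, all of degree at most two. The \DEF{probes} of $A$ are the marked ports of its sketch that are located on $A$ but not at an endpoint of $A$. They are ports of every $K\supseteq A$.

In this section we assume that the sketches and key vertices of the chains involved, and of their descendants, are available. We first show that a query can always skip one child.

\begin{lemma}\label{lem:query}
A query on a chain $A$ of level $\ell\ge1$ can be answered with at most $k-1$ queries on its children and $O(1)$ additional time.
\end{lemma}

\begin{proof}
If $A$ has fewer than $k$ children, we query all of them. Otherwise, call the walls and regions of the sketch its \emph{cells}, and say that a cell touches a child if one of its fibers does. A wall has at most four contacts and a region has at most two arcs, so a cell touches at most eight children. At most $\binom82\cdot300k<\binom k2$ pairs of children are therefore touched by a common cell. Choose a pair $a,b$ that is not. Since every fiber of $A$ belongs to a cell, (F5) applies.

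We query the other $k-2$ children and obtain the port $u$. By locating $u$ among the marked ports of the sketch, we find the cell that contains the fiber at $u$. This cell fails to touch at least one of $a$ and $b$. We leave out such a child and query the other.
\end{proof}

We write $\Query$ for the resulting recursive procedure. Next we show that probes take a map down one level while increasing degrees only by a factor that is independent of $k$.

\begin{lemma}\label{lem:refine}
Let $(K,W)$ be an $\ell$-map with $\ell\ge1$. Let $W'$ consist of $W$ and the fibers of $K$ at all probes of its level-$\ell$ chains. Then $(K,W')$ is an $(\ell-1)$-map, and each of its regions has at most three arcs inside any one arc of $(K,W)$.
\end{lemma}

\begin{proof}
Consider a key vertex of a child of a chain $A$ of $K$. If it is an endpoint of $A$, its anchors are already marked by $W$. Otherwise its anchors are the same in $K$ and in $A$, so they are probes. This proves the first claim.

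Let $R'$ be a region of $(K,W')$, let $\alpha$ be an arc of $(K,W)$, and let $\alpha_1,\dots,\alpha_s$ be the arcs of $R'$ inside $\alpha$, in order. Assume $s\ge2$. For $i<s$, the part of $\alpha$ between $\alpha_i$ and $\alpha_{i+1}$ is the excursion at a new wall $w_i$, so it contains all contacts of $w_i$. In particular, $w_1,\dots,w_{s-1}$ are distinct.

One contact of $w_i$ is a probe. By (F2), $\alpha$ is therefore located on a chain $A$ minus its endpoints, and the probe belongs to $A$. By (F3) with $K^*=A$, the wall $w_i$ is a fiber of $A$ with the same contacts in the same cyclic order. Since one of these is a probe, $w_i$ is a wall of the sketch of $A$.

No $\alpha_i$ contains a marked port of the sketch, since such a port would be a probe and would be marked by $W'$. Hence the walk around the sketch region that contains $\alpha_1$ continues through $w_1,\alpha_2,w_2,\dots,w_{s-1}$, just as the walk around $R'$ does. That region has degree at most two, so $s-1\le2$.
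\end{proof}

Repeated use of Lemma~\ref{lem:refine} would let degrees grow exponentially with the number of levels. The next lemma resets them.

\begin{lemma}\label{lem:restrict}
Let $\alpha_1,\alpha_2,\alpha_3$ be different arcs of an $\ell$-map $(K,W)$, not all on the frame. Let $K^*$ be the union of their carriers. Let $W^*$ consist of the walls required of an $\ell$-map on $K^*$ and the fibers of $K^*$ at the ends of $\alpha_1,\alpha_2,\alpha_3$, viewed as pieces of boundary cycles of $K^*$. Then $(K^*,W^*)$ has at most $168$ arcs. If a fork of $K$ has a contact on each $\alpha_i$, then these three ports are contacts of an essential fork of $(K^*,W^*)$.
\end{lemma}

\begin{proof}
There are at most $3\cdot12+6=42$ walls, and so at most $168$ arcs. By (F3), the three ports are contacts of one fiber of $K^*$. They lie on different arcs of $(K^*,W^*)$ unless that fiber is a wall, because the $\alpha_i$ are disjoint and their ends are marked.
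\end{proof}

In Lemma~\ref{lem:restrict}, and there only, we count a fork that is already a wall of $W^*$ as essential. Such forks are known as soon as $W^*$ is, and the procedure below collects them directly.

\begin{lemma}\label{lem:forks}
Let $R$ be a region of constant degree in an $\ell$-map $(K,W)$. There is a recursive procedure $\Forks(\ell,R)$ that returns the essential forks in $R$ and reads only the data of the carriers of $R$ and their descendants. For every $0\le\lambda\le\ell$, a level-$\ell$ call of $\Query$ or $\Forks$ generates $O((k-1)^{\ell-\lambda})$ calls of level at least $\lambda$, and every call performs $O(1)$ steps of its own.
\end{lemma}

\begin{proof}
The procedure is as follows.
\begin{enumerate}
\item For each triple of arcs of $R$ that are not all on the frame:
\begin{enumerate}
\item Compute the map $(K^*,W^*)$ of Lemma~\ref{lem:restrict}.
\item If $\ell=0$, then $K^*$ has at most three edges, and we find all its forks directly. Otherwise, apply Lemma~\ref{lem:refine} to obtain an $(\ell-1)$-map $(K^*,W')$. Collect all forks in $W'$, including those in $W^*$. In addition, call $\Forks(\ell-1,R')$ for each region $R'$ of $(K^*,W')$ whose arcs lie in at least three different arcs of $(K^*,W^*)$.
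\item Every contact of a fork found in step (b) that lies on one of the three arcs becomes a \emph{candidate}.
\end{enumerate}
\item Compute the fiber of $K$ at each candidate. Return those fibers that have contacts on at least three different arcs of $R$, without duplicates.
\end{enumerate}

By (F4), the walls in step~1 are found with $O(1)$ queries on the at most three chains of $K^*$. A fiber in step~2 has all its contacts on arcs of $R$. By (F3) it is a fiber of the union of the carriers of $R$, so it too is found with $O(1)$ queries of level $\ell$.

\emph{Correctness.} Step~2 returns only essential forks in $R$. Conversely, let $f$ be such a fork, and choose three contacts of $f$ on different arcs. By (F1) they are not all on the frame, so step~1 considers this triple of arcs. By Lemma~\ref{lem:restrict}, the three ports are contacts of a fork $f^*$ of $K^*$ that is a wall of $(K^*,W^*)$ or is essential for it. If $\ell=0$ or $f^*\in W'$, then $f^*$ is found directly. Otherwise $f^*$ lies in a region $R'$ of $(K^*,W')$, and it is essential for this finer map as well. By Lemma~\ref{lem:tree}(b) we recurse on $R'$, and by induction we find $f^*$. In all cases the three ports become candidates, and $f$ is returned.

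\emph{Cost.} By Lemma~\ref{lem:query}, a query of level $\lambda+j$ generates $O((k-1)^j)$ calls of level at least $\lambda$. By Lemma~\ref{lem:tree}(a,b), each triple causes at most $168$ recursive calls of $\Forks$. By Lemma~\ref{lem:refine}, each of these is on a region of degree at most $3\cdot168=504$. A call on such a region makes at most
\[
 \mu\ =\ 168\binom{504}{3}\ =\ 3{,}563{,}364{,}672\ <\ k-1
\]
recursive calls. Let $F_j$ be the largest number of calls of level at least $\lambda$ that it can generate when its level is $\lambda+j$. Then $F_0=O(1)$ and
\[
 F_j\ \le\ \mu F_{j-1}+O((k-1)^j),
\]
so $F_j=O((k-1)^j)$. A larger constant degree in the first call costs only a constant factor.
\end{proof}

\section{An $O(n/B)$ algorithm for the trapezoidal decomposition}\label{sec:trap}

We define maps $(P,U_L),\dots,(P,U_0)$ on the whole polygon. Let $U_{L+1}=\emptyset$. To obtain $U_\ell$, add to $U_{\ell+1}$ the walls required of an $\ell$-map on $P$, and complete the result. Every region of $(P,U_\ell)$ then has degree at most two.

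\begin{lemma}\label{lem:count}
$|U_\ell|=O(n/k^\ell)$.
\end{lemma}

\begin{proof}
We have $|U_L|\le60n_L$. For $\ell<L$, we first add at most $12n_\ell$ walls to $U_{\ell+1}$. A region that receives none of them has no essential fork. A region that receives $s\ge1$ of them is cut into pieces with at most $2+4s\le6s$ arcs in total, and these contain at most $6s$ essential forks by Lemma~\ref{lem:tree}(a). Hence $|U_\ell|\le|U_{\ell+1}|+84n_\ell$, and the claim follows by summing.
\end{proof}

\begin{theorem}\label{thm:tour}
There is a scan-optimal algorithm that lists the marked ports of $(P,U_0)$ on the inner boundary cycle of $P$, in order, each with its fiber. Of the geometry of fibers, it uses only (F1)--(F5).
\end{theorem}

\begin{proof}
The algorithm has three steps.

\begin{enumerate}
\item Scan the input and write out the edge records in order.

\item Call $\Build$ on each level-$L$ chain. This procedure writes the \DEF{file} of a chain into a contiguous piece of memory. The file of an edge is its record, read from the list of step~1. For a chain $A$ of level $\ell\ge1$, we call $\Build$ on its children in order, so that their files are adjacent. We then compute the sketch of $A$. Its required walls take $O(1)$ queries on the children, and its completion takes one call $\Forks(\ell-1,\cdot)$ per region. Finally, we append a header of $O(1)$ words, which holds the sketch, the key vertices, and the addresses of the children.

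The file of a level-$\ell$ chain has $O(k^\ell)$ words. For the analysis, we regard $P$ as a single chain of level $L+1$ whose file is the concatenation of the level-$L$ files. This file has $O(n)$ words.

\item Compute $(P,U_L)$ with $O(1)$ calls of $\Query$ and $\Forks$ at level $L$. Go around the inner boundary cycle, reporting each marked port with its fiber, and calling $\Tour(L,R,\alpha)$ for each arc $\alpha$, where $R$ is the region of $\alpha$.

The procedure $\Tour(\ell,R,\alpha)$ receives a region $R$ of $(P,U_\ell)$ and one of its arcs. If $\ell=0$, it does nothing. Otherwise:
\begin{enumerate}
\item Find the anchors that lie on arcs of $R$ and are located at key vertices of children of the carriers of $R$. Compute their fibers by queries on the carriers, using (F3), and cut $R$ along them.
\item Call $\Forks(\ell-1,\cdot)$ on each piece, and cut along the forks returned.
\item The arc $\alpha$ is now divided into arcs $\alpha_1,\dots,\alpha_s$, which belong to pieces $R_1,\dots,R_s$. For $i=1,\dots,s$, call $\Tour(\ell-1,R_i,\alpha_i)$, and then, if $i<s$, report the port between $\alpha_i$ and $\alpha_{i+1}$ with its fiber.
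\end{enumerate}
\end{enumerate}

\emph{Correctness.} All anchors at endpoints of level-$\ell$ chains are marked by $U_\ell$. An anchor that is newly marked at level $\ell-1$ is therefore located on the carrier of its arc, away from the endpoints, and step~3(a) finds it. So the pieces after step~3(b) are exactly the regions of $(P,U_{\ell-1})$ inside $R$. By induction, $\Tour(\ell,R,\alpha)$ reports the marked ports of $(P,U_0)$ on $\alpha$, in order. A region with two arcs is subdivided twice, with the same result.

\emph{Time.} Consider the tree of all calls of the four procedures. Each call performs $O(1)$ steps of its own, which include passing arguments and results on the stack, and it makes $O(1)$ calls, none of a higher level. At level $\ell$ there is one call of $\Build$ per chain and at most one call of $\Tour$ per arc of $(P,U_\ell)$. By Lemma~\ref{lem:count}, these are $O(n/k^\ell)$ calls. By Lemma~\ref{lem:forks}, for each $\lambda\ge0$ the total number of calls of level at least $\lambda$ is
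\begin{equation}\label{eq:calls}
 \sum_{\ell=\lambda}^{L}O\!\left(\frac{n}{k^\ell}\,(k-1)^{\ell-\lambda}\right)
 \ \le\ O\!\left(\frac n{k^\lambda}\right)\sum_{j\ge0}\left(1-\frac1k\right)^{j}
 \ =\ O\!\left(\frac n{k^\lambda}\right).
\end{equation}
The calls made directly in step~3 are covered by the term $\ell=L$. Taking $\lambda=0$ gives $O(n)$ time.

\emph{I/Os.} We claim that a call of level $\ell$, together with all its descendants, accesses only
\begin{itemize}
\item the files of at most three chains of level $\ell+1$;
\item $O(\ell+1)$ consecutive words of the stack; and
\item the next portion of at most one sequential stream, namely the edge records for $\Build$ and the output for $\Tour$.
\end{itemize}
A call of $\Query$ or $\Build$ stays in the file of one level-$\ell$ chain, and a call of $\Tour$ stays in the files of at most two. A call of $\Forks$ stays in the files of the carriers of its region. These are children of one chain if the caller is $\Build$ or step~3, of at most two chains if the caller is $\Tour$, and of the at most three chains of $K^*$ if the caller is $\Forks$. (When an arc located at an endpoint passes to the next level, we choose a child of its old carrier as its new carrier.) The stack bound holds because the only calls that do not decrease the level are queries, and the calls made by a query do decrease it. This proves the claim.

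Choose a constant $C$ such that each file and the stack segment in the claim have at most $Ck^\ell$ words. If $B<C$, the I/O bound follows from the time bound. Otherwise, let $\lambda$ be the smallest integer with $Ck^\lambda>B$. Call a call \emph{high} if its level is at least $\lambda$, and \emph{low} otherwise.

By~\eqref{eq:calls} there are $O(n/B)$ high calls, and the steps of each cost $O(1)$ I/Os. The low calls form $O(1+n/B)$ maximal subtrees of the call tree. In one such subtree, each of the three files and the stack segment has at most $B$ words and so meets at most two blocks. We can keep these eight blocks in the cache, together with the current block of the stream. The subtree then costs $O(1)$ I/Os, plus the cost of advancing the stream. Both streams have length $O(n)$, so the total is $O(1+n/B)$. The parameter $\lambda$ occurs only in the analysis.
\end{proof}

For vertical fibers, every vertex is a key vertex at level~$0$ and every fork passes through a vertex. So $U_0$ is exactly the set of fibers through the vertices of $P$.

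\begin{corollary}\label{cor:trap}
There is a scan-optimal algorithm that computes the trapezoidal decomposition of a simple polygon, and lists the endpoints of its vertical segments in boundary order.
\end{corollary}

\section{An $O(n/B)$ algorithm for triangulation}\label{sec:tri}

We now carry out the classical conversion from trapezoids to triangles~\cite{CI84,FM84}, using only scans and stacks. Recall that $m$ operations on a stack kept in an array cost $O(1+m/B)$ I/Os with two blocks of cache.

\begin{lemma}\label{lem:route}
Suppose that some items of a list are paired by a noncrossing matching, and that each paired item holds a message and knows whether its partner comes earlier or later. If the list and the messages have total length $m$, then all messages can be delivered to the partners in $O(m)$ time and $O(1+m/B)$ I/Os.
\end{lemma}

\begin{proof}
Copy the list from front to back. At an item with a later partner, push its message on a stack. At an item with an earlier partner, pop a message and attach it. This is the right message because the matching is noncrossing. A backward pass delivers the remaining messages.
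\end{proof}

\begin{theorem}\label{thm:tri}
There is a scan-optimal algorithm that triangulates a simple polygon. Besides the triangles, it outputs the neighbors of each vertex in angular order, with the vertices in boundary order.
\end{theorem}

\begin{proof}
Every trapezoid has one vertex of $P$ on its left side and one on its right side. The segment between them is an edge or a diagonal, and it splits the trapezoid into an upper and a lower part, one of which may be empty.

For an edge $e$, let $u_0$ and $u_m$ be its endpoints, and let $u_1,\dots,u_{m-1}$ be the vertices whose fibers end on the inner side of $e$, in order along $e$. If $m\ge2$, the parts adjacent to $e$ together form the polygon $Q_e=u_0u_1\cdots u_m$. The path $u_0\cdots u_m$ is $x$-monotone, and its interior vertices lie strictly on one side of $e$. If $m=1$, the part adjacent to $e$ is empty. Thus the polygons $Q_e$ partition the input polygon. We proceed as follows.

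\begin{enumerate}
\item Apply Corollary~\ref{cor:trap}. The vertices of each $Q_e$ appear consecutively in its output.

\item Triangulate each $Q_e$ by the usual stack scan. When $u_j$ arrives, as long as the top vertex of the stack forms a strictly convex corner with the vertex below it and $u_j$, output this triangle and pop. Then push $u_j$. At the end, the path on the stack has no strictly convex interior corner. Since $u_1,\dots,u_{m-1}$ lie strictly on the inner side of $e$, only $u_0$ and $u_m$ remain. During the scan we write out, for each $j$, the neighbors $u_i$ of $u_j$ with $i<j$. They appear consecutively and in sorted order.

\item Scan these lists backwards, with a stack of pending sides of triangles. At $u_j$, first pop all sides whose endpoint of smaller index is $u_j$. They are on top, in sorted order, because sides do not cross. Then push the sides $u_iu_j$ with $i<j$, in increasing order of $i$. We now have all neighbors of $u_j$ in $Q_e$ in their cyclic order along $Q_e$, which is their angular order around $u_j$.

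\item For $0<j<m$, the list of $u_j$ is stored at the contact of its fiber on $e$. Send it to the contact at $u_j$ by Lemma~\ref{lem:route}. For a fork, we treat the contact at the vertex as two consecutive items, one for each end of the fork. The matching is noncrossing because the fibers are disjoint inside the polygon.

\item Each vertex now has at most four sorted lists stored next to it, two from its incident edges and two received in step~4. Merge them and remove duplicates.
\end{enumerate}
Steps 2--5 consist of $O(1)$ scans and $O(n)$ stack operations on $O(n)$ words.
\end{proof}

\begin{corollary}\label{cor:path}
There is a scan-optimal algorithm that computes the shortest path between two given vertices $s$ and $t$ inside a simple polygon.
\end{corollary}

\begin{proof}
Scan the sorted adjacency lists of the vertices on one of the two boundary paths from $s$ to $t$. This yields the diagonals that separate $s$ from $t$, in the order in which the shortest path meets them. The funnel algorithm of Lee and Preparata~\cite{LP84} reads these diagonals once, performs $O(n)$ operations at the ends of a double-ended queue, and writes the path sequentially.
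\end{proof}

\section{An $O(n/B)$ algorithm for the medial axis}\label{sec:medial}

We now replace vertical segments by disks. In this section, arithmetic operations and square roots take constant time. We assume \DEF{general position} in the following sense: there is no disk for which four edges of $P$ avoid its interior and meet its boundary in four distinct points. No shear is applied, and ties for the leftmost vertex are broken by the $y$-coordinate. The frame is computed by one scan.

Let $K$ be a nonempty set of edges. For a point $z$ and a unit vector $\nu$, let $D_t(z,\nu)$ be the closed disk with center $z+t\nu$ and radius $t$. These disks are nested as $t$ grows. A disk is \emph{empty} for $K$ if it is contained in the disk bounded by $\Phi$ and its interior avoids $K$. We redefine the basic terms as follows.
\begin{itemize}
\item A \DEF{port} located at $z\in K\cup\Phi$ is a pair $(z,\nu)$ such that $D_t(z,\nu)$ is empty for small $t>0$. At a reflex angle or a free end of $K$, the ports form a \emph{fan} of directions. We also add one \emph{corner port} for each angle smaller than $\pi$ between two edges of $K$. A boundary cycle runs along the sides of the edges, turning through the fans and passing through the corner ports. The frame is one more boundary cycle.
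\item The \DEF{fiber} at $(z,\nu)$ is the largest empty disk $D_t(z,\nu)$. Its \DEF{contacts} are the ports at which it meets $K\cup\Phi$, directed towards its center. A corner port is a fiber by itself.
\item The \DEF{anchors} at a vertex are its corner port, the two extreme ports of its fan, and its port pointing to the left, as far as these exist. At a straight angle they are the two normal ports.
\item A \DEF{query} on $A$ is a port $(z,\nu)$ of some $K\supseteq A$. Its answer is the largest disk $D_t(z,\nu)$ that is empty for $A$, together with the points where it meets $A\cup\Phi$.
\end{itemize}
A port is stored as its edge record, $z$, and $\nu$. Note that an empty disk that meets $K\cup\Phi$ in two points cannot be enlarged at either of them, so it is a fiber.

\begin{lemma}\label{lem:disks}
Facts (F1)--(F5) hold for these definitions.
\end{lemma}

\begin{proof}
(F1) A fiber has at most three contacts on $K$ by general position, and at most one on the frame. Represent each fiber by its center. Then $G(K)$ is the medial axis of the cut-open disk, and (F1) is the standard description of the Voronoi diagram of segments and circular arcs~\cite{Yap87,AK00}. Namely, the medial axis is a finite plane graph. The radii from centers to contacts are disjoint except at their ends, and they sweep the domain as the port moves along the boundary cycles. Exactly one branch of the axis leaves a center between any two consecutive radii.

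(F2) There are at most four anchors at a vertex, and they separate the ports located at the vertex from those on the open edges. This gives the three kinds of arcs, and a marked port on each boundary cycle other than the frame. At the leftmost vertex $v$ of a component of $K$, the port pointing to the left exists. Every other point of its disk is strictly to the left of $v$, so this wall has a contact on the frame or on a component that extends further to the left. Hence the frame is marked, and the union $Z$ of $K$, $\Phi$, and the radii to the contacts of the walls is connected. A cycle in $G(K)-W$ would avoid $Z$ and separate the two contacts of a two-contact fiber on it, which is impossible.

(F3) Deleting edges leaves the ports on retained arcs intact, since a fan can only grow. An empty disk stays empty. If at least two of its contacts are retained, it is still a fiber and has these contacts. If all are retained, it has no others, and their cyclic order is still their order around the disk. A corner port on an arc is not located at an endpoint of a chain, because corner ports there are marked. So both of its edges belong to the carrier, and it remains a corner port.

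(F4) A query on one edge is a problem of constant size. For a union, we take the smallest of the disks and collect the points where it meets the sets. A single query on $K$ gives the fiber.

(F5) The children $a$ and $b$ are disjoint, since otherwise the fiber at an anchor of their common vertex would touch both. Let $D$ be the disk returned for the union of the other children. Let $z$ be a point, other than the location of the query port, where $D$ meets these children or the frame.

We first show that $D$ cannot meet both $a$ and $b$. If it does, let $D'\subseteq D$ be a smallest disk that meets both. Suppose that a point of $a$ lies in the interior of $D'$. Then we can shrink $D'$ slightly towards a point of $b\cap D'$, and it still meets both children, a contradiction. The same holds with $a$ and $b$ exchanged. So $D'$ is empty for $A$ and is a fiber of $A$ that touches both children, contrary to the hypothesis.

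If $D$ misses a child $c\in\{a,b\}$, then leaving out $c$ does not change the answer, because the answer without $c$ is contained in $D$. It therefore suffices to find a port $u$ of $A$ whose fiber touches whichever of $a,b$ is met by $D$. If $z\in a\cup b$, then $z$ is a common endpoint of two children, and any anchor of $A$ at $z$ will do. Otherwise, let $u$ be the port at $z$ directed towards the center of $D$. Suppose that $D$ meets $c$. Shrink $D$ towards $z$ to the smallest disk that still meets $c$. This disk is empty for $A$ and meets $A\cup\Phi$ both at $z$ and at a point of $c$. It is thus the fiber at $u$, and it touches $c$.
\end{proof}

\begin{theorem}\label{thm:medial}
There is a scan-optimal algorithm that computes the medial axis of a simple polygon in general position. For each edge and each reflex vertex, in boundary order, it lists the vertices of the corresponding Voronoi cell in order, each with its maximal disk and the contacts of that disk.
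\end{theorem}

\begin{proof}
By Lemma~\ref{lem:disks}, Theorem~\ref{thm:tour} applies. It remains to identify $U_0$. Before the last completion, the anchors at all vertices are marked, so each arc is located on one open edge, at one vertex, or on the frame. A fiber has at most one contact on such an arc. Every fork is therefore a wall already or is essential.

Hence $U_0$ consists of all forks and all fibers at anchors. The forks are the branch points of the medial axis. The fibers at corner ports are its leaves. The fibers at the ends of fans and at straight angles are the points where a contact passes from one edge or vertex to the next. Between two consecutive reported ports, the medial axis is thus a single straight or parabolic piece. The remaining walls, which come from ports pointing to the left, only subdivide such pieces and can be dropped in a final scan.
\end{proof}

One more scan of the output gives the following.

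\begin{corollary}
There is a scan-optimal algorithm that finds a largest disk contained in a simple polygon in general position.
\end{corollary}

\end{document}
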